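\documentclass[reqno,11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}

\title[A short proof of the count of near-spanning matchings]
{A Short Proof of the Count of Near-Spanning Matchings in Latin Squares and Steiner Triple Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tang and Zhao showed that, for some $c>0$ and all large $n$,
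\begin{itemize}
\item the number of partial transversals with $n-1$ cells in any Latin square of order $n$ is $\left((1\pm n^{-c})\frac{n}{\e^2}\right)^n$;
\item the number of matchings with $\lfloor n/3\rfloor-1$ edges in any Steiner triple system of order $n$ is $\left((1\pm n^{-c})\frac{n}{2\e^2}\right)^{\lfloor n/3\rfloor}$.
\end{itemize}
Their argument rests on the main technical theorems of Montgomery's long proof that these numbers are positive. We give one short proof of both estimates, with $c=1/1000$, in which the only quoted result is Azuma's inequality. In particular, we obtain a short proof of Montgomery's two existence theorems.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Latin squares}

In a Latin square of order $n$, the cells of an $n\times n$ array are filled with $n$ symbols so that no row or column repeats a symbol. A \emph{$j$-transversal} consists of $j$ cells with distinct rows, distinct columns and distinct symbols. We write $T_j(L)$ for the number of $j$-transversals of a Latin square $L$.

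According to the Ryser--Brualdi--Stein conjecture, $T_{n-1}(L)>0$ always holds, and $T_n(L)>0$ holds for odd $n$. Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} found partial transversals with $n-O(\log n/\log\log n)$ cells, and Montgomery~\cite{Mont} then proved that $T_{n-1}(L)>0$ for large $n$. His paper, of about seventy pages, extracts an approximate algebraic structure from an arbitrary Latin square and uses it to build absorbers.

On the enumerative side, Taranenko~\cite{Tar} obtained the bound $T_n(L)\le((1+o(1))n/\e^2)^n$. Glebov and Luria~\cite{GL} reproved it by entropy and showed that it is tight, and Kwan~\cite{Kwan} showed that it is tight for almost all $L$. Lee~\cite{Lee} recently found a precise estimate for $\sum_jT_j(L)$, a sum dominated by the terms with $n-j$ near $n^{2/3}$. For $j=n-1$, Tang and Zhao~\cite{TZ} proved the following theorem, with an unspecified constant $c>0$.

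\begin{theorem}\label{thm:latin}
Let $c=1/1000$. If $n$ is sufficiently large, then every Latin square $L$ of order $n$ satisfies
\[
 \left((1-n^{-c})\frac{n}{\e^2}\right)^n\le T_{n-1}(L)\le\left((1+n^{-c})\frac{n}{\e^2}\right)^n.
\]
\end{theorem}

\subsection{Steiner triple systems}

A Steiner triple system $S$ of order $n$ is a family of $3$-subsets of an $n$-set, called edges, that covers each pair exactly once. This forces $n\equiv1,3\pmod 6$. Let $N_j(S)$ count the matchings of $S$ with $j$ edges, and let $m=\lfloor n/3\rfloor$. There are infinitely many systems with $N_m(S)=0$; see Bryant and Horsley~\cite{BH}. Brouwer~\cite{Brouwer} conjectured that $N_{m-1}(S)>0$, and Montgomery~\cite{Mont} confirmed this for large $n$. The counting version is again due to Tang and Zhao~\cite{TZ}.

\begin{theorem}\label{thm:sts}
Let $c=1/1000$. If $n$ is sufficiently large and $m=\lfloor n/3\rfloor$, then every Steiner triple system $S$ of order $n$ satisfies
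\[
 \left((1-n^{-c})\frac{n}{2\e^2}\right)^m\le N_{m-1}(S)\le\left((1+n^{-c})\frac{n}{2\e^2}\right)^m.
\]
\end{theorem}

The lower bounds in~\cite{TZ} use Montgomery's absorption, addition and almost-cover theorems, his verification of seven pseudorandomness conditions in each of the two settings, and a counting theorem of Glock, Joos, Kim, K\"uhn and Lichev~\cite{GJKL}. The purpose of this paper is to prove Theorems~\ref{thm:latin} and~\ref{thm:sts} without any of these. The proof needs no algebraic structure, no notion of pseudorandomness and no absorbing template, and it treats Steiner triple systems directly, without passing to a random tripartition.

\subsection*{Overview of the proofs}

Both theorems count matchings in a regular linear $3$-uniform hypergraph. We use the absorption method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}. The main step is Theorem~\ref{thm:completion}, which gives a small set $A$ that can be matched together with any much smaller balanced set, up to three vertices. It is proved in three stages.

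First, for almost every two edges $\{v\}\cup e$ and $\{v\}\cup f$ through a common vertex, we find many \emph{switchers}: bounded sets that can be perfectly matched together with either $e$ or $f$. Switchers of this kind, and the idea of working with the edges through a fixed vertex, come from Montgomery~\cite{Mont}, who obtains them from his algebraic analysis. We instead form an auxiliary graph from the choices of $e$ and $f$ that \emph{fail}. If this graph were dense, it would contain a long even cycle that supplies a switcher for one of its own edges, a contradiction. The cycle is found by the method that Janzer~\cite{Janzer} developed for rainbow cycles and applied, in the same kind of auxiliary graph, to a problem of Conlon and Tyomkyn~\cite{CT}. Janzer's work has also been used to build gadgets by Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP}, who take their near-perfect matchings from~\cite{Mont}.

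Second, a chain of switchers forms a \emph{dispenser}, a set that can give up any one pair from a prescribed list and match the rest of itself. Nine suitable pairs and two spare edges turn six uncovered vertices into three. This plays the role of Montgomery's addition structure.

Third, with random lists we can repeat this move until most dispensers are spent. The others give up arbitrary pairs, and the uncovered set has still shrunk by about half. So $O(\log n)$ rounds suffice. This is in the spirit of iterative absorption (see~\cite{BGKLMO}).

The counting uses known methods, for which we include proofs. Outside $A$ we find a nearly uniform fractional perfect matching and use it to guide a random greedy process; compare Bennett and Bohman~\cite{BB} and Kwan, Safavi and Wang~\cite{KSW}. As in~\cite{TZ}, we then complete each resulting matching and bound the overcount. The upper bound is the entropy argument of Glebov and Luria~\cite{GL} and Luria~\cite{Luria}.

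\subsection*{Notation}

Logarithms are natural, and $n$ is always sufficiently large. All asymptotic notation is uniform over the Latin square or triple system, and implied constants are absolute unless a subscript says otherwise. We write $a\pm b$ for a number in $[a-b,a+b]$, and $V(Q)$ for the union of a family $Q$ of sets. Throughout,
\[
 k:=3000,\qquad p:=n^{-1/800},\qquad \ell:=\lceil p^{20}n\rceil=\lceil n^{39/40}\rceil.
\]

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} sets up a common model for the two problems. We prove the completion theorem in Section~\ref{sec:completion}, the lower bound in Section~\ref{sec:lower} and the upper bound in Section~\ref{sec:upper}. Theorems~\ref{thm:latin} and~\ref{thm:sts} are deduced in Section~\ref{sec:main}, and Section~\ref{sec:remarks} contains two remarks.

\section{Preliminary tools}\label{sec:prelim}

\subsection{A common model}

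From now on $\cH$ is a $3$-uniform hypergraph with vertex set $V$ and \emph{classes} $V_1,V_2,V_3$ of size $n$, of one of the following two kinds. Class indices are read modulo $3$.
\begin{itemize}
\item \emph{Latin case.} The classes are the disjoint sets of rows, columns and symbols of a Latin square, and each cell gives an edge. Put $D:=n$ and $m:=n$.
\item \emph{Steiner case.} $\cH$ is a Steiner triple system and $V_1=V_2=V_3=V$. Put $D:=(n-1)/2$ and $m:=\lfloor n/3\rfloor$.
\end{itemize}
In both cases $|V|\in\{3m,3m+1\}$, and $\cH$ is $D$-regular and \emph{linear}: two edges share at most one vertex. Let $\Phi(\cH)$ be the number of matchings with $m-1$ edges.

For $x\in V_i$ and $y\in V_j$ with $i\ne j$, let $x*y$ be the third vertex of the edge through $x$ and $y$. In the Steiner case we also set $x*x:=x$. When either argument is fixed, $*$ is a bijection from the class of the other argument to the third class.

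A \emph{triple} is an element of $V_1\times V_2\times V_3$ with distinct entries, and we also treat it as a set. An \emph{ordered edge} is a triple that forms an edge. A vertex set is \emph{balanced} if it is a disjoint union of triples. This means that it meets the classes equally in the Latin case, and that its size is divisible by $3$ in the Steiner case. A set is \emph{matchable} if it is the vertex set of a (possibly empty) matching. Finally, $\{a,b\}$ is a \emph{$v$-pair} if $\{v,a,b\}$ is an edge. For each $v$ there are $D$ such pairs, and they are pairwise disjoint.

\subsection{Concentration}

We use Azuma's inequality and its usual corollary; see~\cite{McD}.

\begin{lemma}\label{lem:azuma}
If $Z_0,\dots,Z_s$ is a martingale with $|Z_{j+1}-Z_j|\le b$ for all $j$, then for every $\lambda>0$,
\[
 \PP(|Z_s-Z_0|\ge\lambda)\le2\exp\left(-\frac{\lambda^2}{2sb^2}\right).
\]
The same bound holds for $\PP(|X-\EE X|\ge\lambda)$ if $X$ is a function of $s$ independent random variables and changing one of them changes $X$ by at most $b$.
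\end{lemma}

\section{The completion theorem}\label{sec:completion}

This section proves the following statement.

\begin{theorem}\label{thm:completion}
There is a balanced set $A\subseteq V$ with $|A|=O(pn\log n)$ such that, for every balanced $W\subseteq V\setminus A$ with $|W|=3\ell$, the hypergraph $\cH[A\cup W]$ has a matching that covers all but three of its vertices.
\end{theorem}

\subsection{Switchers}

\begin{definition}
Let $e$ and $f$ be distinct $v$-pairs. A \emph{switcher} for $e,f$ is a set $S\subseteq V\setminus(e\cup f)$ with $|S|\le6k$ such that $S\cup e$ and $S\cup f$ are both matchable. We call $e$ and $f$ \emph{exchangeable} if every set of at most $n^{0.999}$ vertices is disjoint from some switcher for $e,f$.
\end{definition}

\begin{lemma}\label{lem:switch}
There are only $o(n^3)$ ways to choose a vertex $v$ and two distinct $v$-pairs that are not exchangeable.
\end{lemma}

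\begin{proof}
Define a graph $\Gamma$ on $V\times V$ by joining $(x,x')$ to $(y,y')$ if, for some $v$, the sets $\{x,y\}$ and $\{x',y'\}$ are distinct $v$-pairs that are not exchangeable. We call $v$ the \emph{center} of this edge. It suffices to fix $\delta>0$ and to reach a contradiction, for large $n$, from the assumption that $\Gamma$ has at least $\delta n^3$ edges.

For each edge $\gamma$ of $\Gamma$ as above, choose a set $F(\gamma)$ of at most $n^{0.999}+5$ vertices that meets every switcher for $\{x,y\},\{x',y'\}$ and contains the five distinct vertices $x,x',y,y',v$. Say that the step from $(x,x')$ to $(y,y')$ \emph{hits} a set $F$ if one of $y,y',v$ lies in $F$. Given $(x,x')$, each of $y,y',v$ determines the other two, by linearity. Hence $\Gamma$ has maximum degree at most $3n$, and at most $3|F|$ steps from a given vertex hit $F$.

Let $\omega_j(z,z')$ count the walks of length $j$ from $z$ to $z'$ in $\Gamma$. Then $\Lambda_j:=\sum_{z,z'}\omega_j(z,z')^2$ is the number of closed walks of length $2j$, and equals the sum of the $2j$-th powers of the eigenvalues of $\Gamma$. The largest eigenvalue is at least the average degree, so $\Lambda_k\ge(2\delta n/9)^{2k}$. By H\"older's inequality,
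\begin{equation}\label{eq:holder}
 \Lambda_{k-1}\le(9n^2)^{1/k}\Lambda_k^{1-1/k}=O_\delta(n^{2/k-2})\,\Lambda_k.
\end{equation}

Let $\cC$ be the set of walks $z_0z_1\dots z_{k+1}$ whose last step hits $F(z_0z_1)\cup\dots\cup F(z_{k-1}z_k)$. Each walk of length $k$ extends to $O(n^{0.999})$ members of $\cC$. Also, at most $\omega_k(z_0,z_k)$ members of $\cC$ have given values of $z_0,z_k,z_{k+1}$, and given $z_{k+1}$ there are at most $3n$ choices of $z_k$. These two observations give, respectively,
\[
 \sum_{\cC}\omega_k(z_0,z_k)=O(n^{0.999})\,\Lambda_k
 \qquad\text{and}\qquad
 \sum_{\cC}\frac{\omega_{k-1}(z_0,z_{k+1})^2}{\omega_k(z_0,z_k)}\le3n\Lambda_{k-1}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:holder}, the number of closed walks of length $2k$ that begin with a member of $\cC$ is
\[
 \sum_{\cC}\omega_{k-1}(z_0,z_{k+1})=O_\delta\bigl(n^{(2/k-0.001)/2}\bigr)\Lambda_k=o(\Lambda_k).
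\]
So there is a closed walk $z_0z_1\dots z_{2k-1}z_0$ none of whose $4k$ rotations and reflections begins with a member of $\cC$.

Write $z_j=(x_j,x_j')$ and let $v_j$ be the center of $z_jz_{j+1}$, with indices modulo $2k$. If we leave the edge $z_jz_{j+1}$ along the walk in either direction, none of the next $k$ steps hits $F(z_jz_{j+1})$. Thus, in the list of all $6k$ terms $x_i,x_i',v_i$, the only terms in $F(z_jz_{j+1})$ are the five that belong to the edge $z_jz_{j+1}$. Those five are distinct and $j$ is arbitrary, so all $6k$ terms are distinct.

Consider the edges $E_j:=\{x_j,v_j,x_{j+1}\}$ and $E_j':=\{x_j',v_j,x_{j+1}'\}$ of $\cH$. Each of
\[
 \{E_0',E_1,E_2',E_3,\dots,E_{2k-1}\}\qquad\text{and}\qquad\{E_0,E_1',E_2,E_3',\dots,E_{2k-1}'\}
\]
is a perfect matching of our $6k$ vertices. Let $S$ consist of these vertices other than $x_0,x_1,x_0',x_1',v_0$. Deleting $E_0'$ from the first matching and $E_0$ from the second shows that $S$ is a switcher for $\{x_0,x_1\},\{x_0',x_1'\}$. But $S$ is disjoint from $F(z_0z_1)$, a contradiction.
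\end{proof}

\subsection{Dispensers}

Call a $v$-pair \emph{good} if it is exchangeable with at least $2D/3$ other $v$-pairs. By Lemma~\ref{lem:switch}, only $o(n^2)$ pairs in total are not good. Averaging over the edges of the regular hypergraph $\cH$, we find an ordered edge $r=(r_1,r_2,r_3)$ such that, for each $i$, all but $o(n)$ of the $r_i$-pairs are good. Fix $r$ for the rest of this section, and let $P_i$ be the set of good $r_i$-pairs.

A \emph{dispenser} for a nonempty family $Q\subseteq P_i$ is a set $B\supseteq V(Q)$ such that $B\setminus e$ is matchable for every $e\in Q$.

\begin{lemma}\label{lem:dispenser}
Let $\varnothing\ne Q\subseteq P_i$ and $F\subseteq V$, with $|Q|+|F|\le pn\log^3n$. Then $Q$ has a dispenser $B$ such that $|B|=O(|Q|)$ and $B\setminus V(Q)$ is disjoint from $F$.
\end{lemma}

\begin{proof}
Given two members of $Q$, at least $D/3$ of the $r_i$-pairs are exchangeable with both. List $Q$ in any order and insert such a pair between each two consecutive members, choosing the new pairs to be distinct and disjoint from $F\cup V(Q)$. This gives disjoint pairs $e_1,\dots,e_q$, where $q=2|Q|-1$, such that $e_j$ and $e_{j+1}$ are exchangeable for all $j<q$. Since $pn\log^3n=o(n^{0.999})$, we can greedily choose switchers $S_j$ for $e_j,e_{j+1}$ that are disjoint from $F$, from $e_1,\dots,e_q$ and from each other. Let $B$ be the union of all these pairs and switchers. For each $a$, the set
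\[
 B\setminus e_a=\bigcup_{1\le j<a}(S_j\cup e_j)\ \cup\bigcup_{a\le j<q}(S_j\cup e_{j+1})
\]
is a disjoint union of matchable sets.
\end{proof}

\subsection{Merging two triples}

Let $x,y,g,h\in V_1\times V_2\times V_3$. In the application, $x$ and $y$ will be uncovered triples, and $g$ and $h$ will be spare edges. For each $i\in\{1,2,3\}$, define $a_{ij}\in V_{i+1}$ and $b_{ij}\in V_{i-1}$ successively for $j=1,2,3$ by
\begin{equation}\label{eq:route}
 a_{i1}:=x_{i-1}*g_i,\qquad a_{i2}:=b_{i1}*h_i,\qquad a_{i3}:=b_{i2}*y_i,\qquad b_{ij}:=a_{ij}*r_i.
\end{equation}
Put $e_{ij}:=\{a_{ij},b_{ij}\}$. Unless $a_{ij}=r_i$, this is the $r_i$-pair that contains $a_{ij}$. The next fact is immediate from \eqref{eq:route}.

\begin{fact}\label{fact:merge}
Suppose that $x,y,g,h$ are triples, that $e_{ij}\in P_i$ for all $i,j$, and that these thirteen sets are pairwise disjoint. Then the nine edges
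\[
 \{x_{i-1},g_i,a_{i1}\},\qquad\{b_{i1},h_i,a_{i2}\},\qquad\{b_{i2},y_i,a_{i3}\}\qquad(i=1,2,3)
\]
form a matching. It covers the union of the thirteen sets except for the balanced set $\{b_{13},b_{23},b_{33}\}$.
\end{fact}

\begin{lemma}\label{lem:generic}
Let $x$ and $y$ be triples disjoint from $r$, and let $F\subseteq V$ satisfy $|F|\le pn\log^2n$. For all but an $o(1)$ proportion of the pairs $(g,h)$ of ordered edges, the $24$ vertices $g_i,h_i,a_{ij},b_{ij}$ are distinct and lie outside $F$, and $e_{ij}\in P_i$ for all $i,j$.
\end{lemma}

\begin{proof}
Choose $g_1,h_1\in V_1$ and $g_2,h_2\in V_2$ independently and uniformly, and put $g_3:=g_1*g_2$ and $h_3:=h_1*h_2$. Every pair of ordered edges arises with probability $n^{-4}$, and $g,h$ are ordered edges whenever the conclusion holds. So it suffices to prove that the conclusion has probability $1-o(1)$.

The three variables $(g_i,h_i)$ are pairwise independent, and $(g_i,h_i)$ is uniform on $V_i\times V_i$. Fix $i$. The vertex $a_{i2}$ depends bijectively on each of $g_i,h_i$ when the other is fixed, so $g_i,h_i,a_{i2}$ are uniform and pairwise independent. In each of the lists
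\begin{equation}\label{eq:lists}
 (g_i,a_{i1},b_{i1}),\qquad(h_i),\qquad(a_{i2},b_{i2},a_{i3},b_{i3}),
\end{equation}
every term is a bijective function of the first. Thus each of the $24$ vertices is uniform on its class, and any two that lie in different lists, among the nine lists \eqref{eq:lists}, are independent. With probability $1-o(1)$, therefore, vertices from different lists are distinct, none of the $24$ lies in $F\cup x\cup y$, and $e_{ij}\in P_i$ for all $i,j$.

In this event, $\{x_{i-1},g_i,a_{i1}\}$ and $\{y_i,b_{i2},a_{i3}\}$ are edges. Since $x_{i-1}\ne r_i$ and $y_i\ne r_i$, neither $\{g_i,a_{i1}\}$ nor $\{b_{i2},a_{i3}\}$ is an $r_i$-pair. Hence $g_i\notin e_{i1}$ and $e_{i2}\ne e_{i3}$. Distinct $r_i$-pairs are disjoint, so no list contains a repeated vertex.
\end{proof}

\subsection{Halving the uncovered set}

\begin{lemma}\label{lem:halve}
Let $1\le t\le p^{20}n$ be an integer and put $t':=7\lfloor t/14\rfloor$. Let $r\subseteq F\subseteq V$ with $|F|\le pn\log^2n$. There is a set $A\subseteq V\setminus F$ with $|A|=O(pn)$ and the following property. For every balanced $W\subseteq V\setminus(A\cup r)$ of size $3(t+1)$, some matching of $\cH[A\cup W]$ covers all of $A\cup W$ except for a balanced set of size $3(t'+1)$.
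\end{lemma}

\begin{proof}
Put $s:=t\lceil pn/t\rceil$, so that $pn\le s\le2pn$. We fill $10s$ slots with independent random samples. The first $s$ slots receive uniformly random ordered edges. For each of the nine \emph{types} $(i,j)\in\{1,2,3\}^2$, there are $s$ further slots, split into $t$ \emph{batches} of equal size, and these receive uniformly random members of $P_i$. A sample is \emph{kept} if it is disjoint from $F$ and from the samples in all other slots.

Let $x$ and $y$ be triples disjoint from $r$, and let $\cB$ be a set of batches that includes more than $t/14$ of each type. Let $X=X(x,y,\cB)$ count the pairs $(g,h)$ of distinct kept edges such that, for all $i,j$, the set $e_{ij}$ given by \eqref{eq:route} is a kept sample in a batch of $\cB$ of type $(i,j)$.

\begin{claim}\label{claim:many}
With probability $1-o(1)$, we have $X(x,y,\cB)>4ts$ for all such $x,y,\cB$.
\end{claim}

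\begin{proof}
Fix $x,y,\cB$. There are $\Omega(s^{11})$ ways to choose a slot for $g$, another for $h$, and one slot of each type from the batches in $\cB$. For each choice, $(g,h)$ satisfies the conclusion of Lemma~\ref{lem:generic} with probability $1-o(1)$. Given such $g$ and $h$, the other nine slots hold the respective pairs $e_{ij}$ with probability at least $n^{-9}$. Every remaining sample meets these $24$ vertices with probability $O(1/n)$, so all eleven samples are then kept with probability $1-O(p)$. A kept sample occupies only one slot, so different successful choices give different pairs $(g,h)$. Hence
\[
 \EE X=\Omega(s^{11}n^{-9})=\Omega(p^9s^2).
\]
In particular $\EE X>8ts$, because $t\le p^{19}s$.

Next, each kept sample is involved in at most $2s$ of the pairs $(g,h)$ counted by $X$. This is clear for a kept edge. A kept sample of type $(i,j)$ leaves two options for $a_{ij}$. Together with $h$, the vertex $a_{ij}$ determines $g_i$, and $g_i$ determines $g$ because kept edges are disjoint. Now change the sample in one slot. This can affect the old sample, the new sample, at most three samples that become kept, and at most three that cease to be kept. So $X$ changes by at most $16s$, and Lemma~\ref{lem:azuma} gives
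\[
 \PP(X\le4ts)\le\PP(X\le\EE X/2)\le2\exp\bigl(-\Omega(p^{18}s)\bigr)=\exp\bigl(-\Omega(p^{19}n)\bigr).
\]
There are at most $n^62^{9t}=\exp(O(p^{20}n))$ choices of $x,y,\cB$, so a union bound proves the claim.
\end{proof}

Fix an outcome as in Claim~\ref{claim:many}. To each batch assign the family of its kept samples. If a batch of type $(i,j)$ has none, assign to it a single pair from $P_i$ that is disjoint from $F$ and from everything chosen so far. Apply Lemma~\ref{lem:dispenser} to these $9t$ families in turn, each time forbidding $F$, the kept edges, all assigned pairs and all earlier dispensers. We obtain one dispenser for each batch. The dispensers have total size $O(s)$, and they are disjoint from each other, from the kept edges and from $F$. Let $A$ be the union of the dispensers and the kept edges.

Given $W$, we build the matching in steps and update $W$ as we go. Each step uses two kept edges and one dispenser of each type. When $u$ dispensers of each type are unused, the uncovered vertices will be partitioned into the unused dispensers, the unused kept edges, and a balanced set $W$ of size $3(u+1)$ disjoint from $r$. This holds at the start, with $u=t$.

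Suppose that $u>t/14$. Then $u\ge1$, so $W$ contains disjoint triples $x$ and $y$. Let $\cB$ consist of the batches whose dispensers are unused. At most $2t$ kept edges have been used, and they occur in at most $4ts$ pairs $(g,h)$. So $X(x,y,\cB)$ counts some pair $(g,h)$ of unused edges. Add to the matching the nine edges from Fact~\ref{fact:merge}, and a perfect matching of $B\setminus e_{ij}$ for each $i,j$, where $B$ is the dispenser containing $e_{ij}$. In $W$, replace $x\cup y$ by $\{b_{13},b_{23},b_{33}\}$. This restores the invariant with $u-1$ in place of $u$.

The steps end when $u=\lfloor t/14\rfloor$. Now add all unused kept edges to the matching, and match each unused dispenser apart from one of its assigned pairs. This leaves $3u$ pairs from each of $P_1,P_2,P_3$, and their union is balanced. Together with $W$, they form a balanced set of size $18u+3(u+1)=3(t'+1)$.
\end{proof}

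\begin{proof}[Proof of Theorem~\ref{thm:completion}]
Let $t_0:=\ell-1$ and $t_{j+1}:=7\lfloor t_j/14\rfloor\le t_j/2$. Let $J=O(\log n)$ be the first index with $t_J=0$. For $j=0,\dots,J-1$, let $A_j$ be given by Lemma~\ref{lem:halve} with $t=t_j$ and $F=r\cup A_0\cup\dots\cup A_{j-1}$. This is allowed because $|F|=O(pn\log n)$. Put $A:=r\cup A_0\cup\dots\cup A_{J-1}$.

Given $W$, put $W_0:=W$. For $j=0,\dots,J-1$ in turn, match all of $A_j\cup W_j$ except for a balanced set $W_{j+1}$ of size $3(t_{j+1}+1)$. This is possible because $W_j\subseteq W\cup A_0\cup\dots\cup A_{j-1}$ is disjoint from $A_j\cup r$. These matchings and the edge $r$ cover all of $A\cup W$ except for the three vertices of $W_J$. This also shows that $A\cup W$ is balanced. Since $|A|=o(n)$, at least one such $W$ exists, and so $A$ is balanced.
\end{proof}

\section{The general lower bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
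We have $\Phi(\cH)\ge(D/\e^2)^m\exp\bigl(-O(pn\log^2n)\bigr)$.
\end{theorem}

Let $A$ be given by Theorem~\ref{thm:completion}. Let $U$ be $V\setminus A$, with one more vertex removed if $|V|=3m+1$. Then $U$ is balanced. Put
\[
 M:=|U|/3,\qquad T:=M-\ell,\qquad\beta:=p\log n.
\]
Both $|V\setminus U|$ and $m-T$ are $O(\beta n)$. We will count the matchings with $T$ edges in $\cH[U]$. The first step is to correct, by weights, the irregularity caused by removing $A$.

\begin{lemma}\label{lem:weights}
The edges of $\cH[U]$ can be given weights $w(e)=(1+O(\beta))/D$ such that $\sum_{e\ni v}w(e)=1$ for all $v\in U$.
\end{lemma}

\begin{proof}
For $v\in U$, let $K_v$ be the part of $U$ outside the class of $v$ in the Latin case, and let $K_v:=U$ in the Steiner case. By linearity, $v$ has degree $\deg(v)=D-O(\beta n)$ in $\cH[U]$, and its neighborhood $N(v)$ in $\cH[U]$ consists of all but $O(\beta n)$ vertices of $K_v$.

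Given any weights $w$, write $\sum_{e\ni v}w(e)=\mu+f(v)$, where $\mu$ is the average of the left side over $v\in U$. Then $f$ sums to zero on each $K_v$. In the Latin case this holds because $U$ is balanced and each edge meets each class once. Replace every $w(e)$ by $w(e)-D^{-1}\sum_{u\in e}f(u)$. The total weight at $v$ becomes
\[
 \mu+\left(1-\frac{\deg(v)}D\right)f(v)-\frac1D\sum_{u\in N(v)}f(u)=\mu+O(\beta\|f\|_\infty).
\]
So this operation at least halves $\|f\|_\infty$, and it changes each weight by at most $3\|f\|_\infty/D$.

Start from the constant weight $1/D$, for which $\|f\|_\infty=O(\beta)$, and iterate. The weights converge to values $(1+O(\beta))/D$ for which all vertices have the same total weight. This total is $1+O(\beta)$, and we divide by it.
\end{proof}

\begin{lemma}\label{lem:greedy}
The hypergraph $\cH[U]$ has at least $(D/\e^2)^T\exp(-O(\beta n))$ matchings with $T$ edges.
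\end{lemma}

\begin{proof}
Take $w$ from Lemma~\ref{lem:weights} and put $U_0:=U$. For $0\le j<T$, choose an edge inside $U_j$ with probability proportional to its weight, and delete its vertices to obtain $U_{j+1}$. For every $v\in U$, deleted or not, let $d_j(v)$ be the total weight of the edges $\{v,a,b\}$ with $a,b\in U_j$. For $j\le T$, define
\[
 q_j:=1-j/M,\qquad Y_j(v):=d_j(v)/q_j^2,\qquad\eps_j:=n^{-1/3}q_j^{-10}.
\]
Then $Y_0(v)=1$. Also $q_j\ge\ell/M\ge n^{-1/40}$, so $n^{-1/3}\le\eps_j\le n^{-1/12}$. The process \emph{fails} at the first time $j\le T$ at which $|Y_j(v)-1|>\eps_j$ for some $v$. In that case we stop it and freeze all the variables $Y_j(v)$.

We first show that failure is unlikely. Condition on the history up to a time $j<T$ at which the process has not failed. The total weight inside $U_j$ is
\begin{equation}\label{eq:total}
 \frac13\sum_{v\in U_j}d_j(v)=(1\pm\eps_j)(M-j)q_j^2.
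\end{equation}
So the next edge meets two given vertices $a,b\in U_j$ in at least one vertex with probability
\[
 \frac{d_j(a)+d_j(b)-O(1/n)}{(1\pm\eps_j)(M-j)q_j^2}=\frac{2\pm5\eps_j}{M-j}.
\]
Since $1/(M-j)=o(\eps_j)$, the conditional expectation of $Y_{j+1}(v)$ is
\[
 Y_j(v)\left(1-\frac{2\pm5\eps_j}{M-j}\right)\left(1+\frac1{M-j-1}\right)^2=Y_j(v)\pm\frac{6\eps_j}{M-j}.
\]
Up to any time $i\le T$, the sum of these expected changes has absolute value at most
\[
 \sum_{j<i}\frac{6\eps_j}{M-j}=\frac{6n^{-1/3}}M\sum_{j<i}q_j^{-11}\le6n^{-1/3}\int_{q_i}^1q^{-11}\,dq\le0.6\,\eps_i.
\]
Subtracting this sum of expected changes from $Y_i(v)-1$ gives a martingale starting at $0$. Failure at time $i$ requires it to exceed $0.4\,\eps_i\ge0.4\,n^{-1/3}$ in absolute value, for some $v$. An edge meets at most three $v$-pairs, so $d_j(v)$ changes by $O(1/n)$ in one step. The martingale therefore has increments $O(n^{-1}q_T^{-2}+\ell^{-1})=O(n^{-19/20})$. By Lemma~\ref{lem:azuma} and a union bound over $v$ and $i$, the process fails with probability at most $O(n^2)\exp(-\Omega(n^{7/30}))<1/2$.

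By \eqref{eq:total} and $\eps_j\le\beta$, each sequence of $T$ edges along which the process does not fail has probability at most
\[
 \prod_{j<T}\frac{(1+O(\beta))M^2}{D(M-j)^3}\le\e^{O(\beta n)}\frac{M^{2T}}{D^T(T!)^3}.
\]
These probabilities sum to at least $1/2$, and each matching arises from at most $T!$ sequences. Since $T!\ge(T/\e)^T$, the number of matchings is at least
\[
 \e^{-O(\beta n)}\frac{D^T(T!)^2}{M^{2T}}\ge\e^{-O(\beta n)}\left(\frac D{\e^2}\right)^T\left(\frac TM\right)^{2T}.
\]
Finally, $(T/M)^T=(1+\ell/T)^{-T}\ge\e^{-\ell}$ and $\ell\le\beta n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Each matching counted in Lemma~\ref{lem:greedy} leaves a balanced set $W\subseteq U$ of size $3\ell$ uncovered. By Theorem~\ref{thm:completion}, it extends to a matching that covers all but three of the $3m$ vertices of $A\cup U$, and so has $m-1$ edges. A matching with $m-1$ edges contains $\binom{m-1}T\le n^{m-T}$ matchings with $T$ edges. Since $m-T=O(\beta n)$, we obtain
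\[
 \Phi(\cH)\ge n^{-(m-T)}\left(\frac D{\e^2}\right)^T\e^{-O(\beta n)}\ge\left(\frac D{\e^2}\right)^m\e^{-O(\beta n\log n)}.\qedhere
\]
\end{proof}

\section{An entropy upper bound}\label{sec:upper}

The argument of~\cite{GL,Luria} is especially short for linear hypergraphs. We phrase it in terms of a random procedure.

\begin{theorem}\label{thm:upper}
We have $\Phi(\cH)\le(D/\e^2)^m\exp\bigl(O(\sqrt n)\bigr)$.
\end{theorem}

\begin{proof}
A matching with $m-1$ edges misses at most four vertices, so there are $O(n^4)$ choices for its vertex set $Z$. Fix $Z$, and give its vertices independent uniform priorities in $[0,1]$. Repeatedly take the uncovered vertex of highest priority, and cover it by a uniformly random edge through it that lies in the uncovered part of $Z$. Stop if there is no such edge.

Let $R$ be a perfect matching of $\cH[Z]$. Given the priorities, the procedure can produce $R$ only by choosing its edges in decreasing order of their highest priority. It does so with probability $\prod_{e\in R}\nu(R,e)^{-1}$, where $\nu(R,e)$ is the number of options at the step when $e$ is chosen. These probabilities sum to at most $1$. Averaging over the priorities and using Jensen's inequality, we get
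\begin{equation}\label{eq:kraft}
 \sum_R\exp\Bigl(-\sum_{e\in R}\EE\log\nu(R,e)\Bigr)\le1.
\end{equation}

Fix $R$ and $e\in R$, and condition on the priorities in $e$. Let the highest be $\tau$, attained at $v$. By linearity, any other edge of $\cH[Z]$ through $v$ meets two distinct edges of $R\setminus\{e\}$. It is an option only if all six vertices of those edges have priority below $\tau$. So the conditional expectation of $\nu(R,e)$ is at most $1+D\tau^6$. Since $\tau^3$ is uniform on $[0,1]$, Jensen's inequality gives
\[
 \EE\log\nu(R,e)\le\int_0^1\log(1+Dy^2)\,dy=\log D-2+\int_0^1\log\left(1+\frac1{Dy^2}\right)dy\le\log D-2+\frac\pi{\sqrt D},
\]
where we used $\int_0^\infty\log(1+y^{-2})\,dy=\pi$. By \eqref{eq:kraft}, there are at most $(D/\e^2)^{m-1}\exp(\pi m/\sqrt D)$ choices of $R$. Summing over $Z$ proves the theorem.
\end{proof}

\section{Latin squares and Steiner triple systems}\label{sec:main}

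\begin{proof}[Proof of Theorems~\ref{thm:latin} and~\ref{thm:sts}]
Since $m=\Theta(n)$, Theorems~\ref{thm:lower} and~\ref{thm:upper} give
\[
 \Phi(\cH)^{1/m}=\bigl(1+O(n^{-1/800}\log^2n)\bigr)\frac D{\e^2}.
\]
In the Latin case, $\Phi(\cH)=T_{n-1}(L)$ and $D=m=n$. In the Steiner case, $\Phi(\cH)=N_{m-1}(S)$ and $D=(1-1/n)\,n/2$. In both cases the relative error is less than $n^{-1/1000}$ for large $n$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection*{Matchings of other sizes}
Tang and Zhao also estimate $T_j(L)$ and $N_j(S)$ for smaller $j$ \cite[Theorem~1.3]{TZ}, and we have not reproved those estimates. Their derivation depends on~\cite{Mont} only through Theorems~\ref{thm:latin} and~\ref{thm:sts}, so the proof above removes that dependence as well.

\subsection*{The last three vertices}
The move in Fact~\ref{fact:merge} turns two uncovered triples into one, so it cannot remove the last triple. No move that works in every Latin square can do so, because the addition table of $\mathbb Z_n$ has no $n$-transversal when $n$ is even. Our argument makes no use of the parity of $n$, and it does not address Ryser's conjecture for odd $n$.

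\end{document}
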